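\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Rich}{\mathcal{R}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\PsP}{\mathsf{P}^{\#\mathsf{P}}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Eval}{Eval}

\title[On extensions of Verma modules]{On combinatorial formulas for extensions of Verma modules}
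\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kazhdan--Lusztig $R$-polynomials are graded Euler characteristics of the $\Ext$ groups between Verma modules, or equivalently of the cohomology of open Richardson varieties. We prove that computing the dimensions of these groups for $\mathfrak{sl}_n(\C)$ is $\PSPACE$-complete. Hence no counting formula, even one with signs, can repair the Gabber--Joseph conjecture, unless $\PSPACE=\PsP$. We also prove that, in Kac--Moody type, the Betti numbers of an open Richardson variety are not determined by its Bruhat interval.
\end{abstract}
\subjclass{17B10, 14M15, 05E14, 68Q17}
\maketitle

\section{Introduction}

The \emph{Kazhdan--Lusztig $R$-polynomials} $R_{u,v}(q)$ of a Coxeter group $W$ determine its Kazhdan--Lusztig polynomials $P_{u,v}(q)$ \cite{KL} and their parabolic analogs \cite{Deodhar2}. When $W$ is the Weyl group of a semisimple or Kac--Moody group, $R_{u,v}(q)$ counts the $\mathbb{F}_q$-points of the \emph{open Richardson variety} $\Rich_{u,v}$, a smooth variety of dimension $\ell(u,v)=\ell(v)-\ell(u)$. For a semisimple Lie algebra, the cohomology of $\Rich_{u,v}$ computes the groups $\Ext^i(M_u,M_v)$ between Verma modules in the principal block of category $\mathcal{O}$ (see Theorem~\ref{thm:ext}).

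The polynomials themselves are combinatorial in two senses. First, they have counting formulas \cite{Deodhar1,Dyer,Brenti}. Second, the \emph{Combinatorial Invariance Conjecture} of Lusztig and Dyer, a proof of which was recently announced in \cite{OpenAI}, says that they depend only on the Bruhat interval $[u,v]$ as a poset. By Barkley--Gaetz \cite{BG}, this implies the corresponding statement for the parabolic polynomials. The $\Ext$ groups are understood far less well.

\begin{question}\label{q:main}
Do these two properties lift from $R_{u,v}(q)$ to the groups behind it?
\begin{itemize}
\item[(a)] Is there a combinatorial formula for $\dim\Ext^i(M_u,M_v)$?
\item[(b)] Are the Betti numbers of $\Rich_{u,v}$ determined by the poset $[u,v]$?
\end{itemize}
\end{question}

Part (a) goes back to Gabber and Joseph \cite{GJ}, whose conjecture was that these dimensions are, up to sign, the coefficients of $R_{u,v}(q)$. Boe \cite{Boe} disproved this, and the problem of finding a correct formula has remained open. Answers are known for the highest group \cite{Carlin}, for $\Ext^1$ \cite{Abe}, and for families such as those related to $q,t$-Catalan numbers \cite{GL}. Recently Barkley--Gaetz--Lam \cite{BGL} proved the Gabber--Joseph formula, and combinatorial invariance, for the second-highest group.

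Our main result determines the complexity of the general problem.

\begin{theorem}\label{thm:pspace}
Given permutations $u\le v$ in $S_n$ and an integer $i$, the problem of computing $\dim\Ext^i(M_u,M_v)$ for $\mathfrak{sl}_n(\C)$ is $\PSPACE$-complete under polynomial-time Turing reductions.
\end{theorem}

The usual formalization of a \emph{signed combinatorial formula} is membership in $\GapP$, the class of differences of two functions in $\#\mathsf{P}$ \cite{FFK,Pak}. Such a function is a signed count of objects which have polynomial size and can be recognized in polynomial time.

\begin{corollary}\label{cor:no-formula}
Unless $\PSPACE=\PsP$, the function $(u,v,i)\mapsto\dim\Ext^i(M_u,M_v)$ on symmetric groups is not in $\GapP$. It cannot even be computed in polynomial time from values of $\GapP$ functions.
\end{corollary}

\begin{remark}
By the formulas cited above, the coefficients of the ordinary and parabolic $R$- and $P$-polynomials of $S_n$ are in $\GapP$. This class is closed under exponential sums and polynomial products \cite{FFK}. Corollary~\ref{cor:no-formula} therefore also excludes every formula assembled in this way from Kazhdan--Lusztig data. A proof of $\#\mathsf{P}$-hardness would not exclude these. The hypothesis cannot be dropped: if $\PSPACE=\PsP$, then the second assertion fails by Theorem~\ref{thm:pspace}.
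\end{remark}

Our second result is an unconditional negative answer to Question~\ref{q:main}(b) in Kac--Moody type.

\begin{theorem}\label{thm:not-invariant}
There are two symmetric generalized Cartan matrices of rank $10$ with the same Coxeter system $(W,S)$, and an element $v\in W$ of length $20$, such that $\dim H^7(\Rich_{e,v};\C)$ is different for the two flag varieties.
\end{theorem}

The two varieties have the same Bruhat interval and the same point count. The example does not settle Question~\ref{q:main}(b) for finite Weyl groups.

Section~\ref{sec:prelim} collects the results on Richardson varieties that we use. In Section~\ref{sec:triples} we attach a Richardson variety of type $A$ to any \emph{triple system}, and in Theorem~\ref{thm:universal} we compute its cohomology in an arbitrarily large range of degrees. Theorem~\ref{thm:pspace} and Corollary~\ref{cor:no-formula} are deduced from this in Section~\ref{sec:applications}. Section~\ref{sec:invariance}, which is independent of the previous two, proves Theorem~\ref{thm:not-invariant}.

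\section{Preliminaries}\label{sec:prelim}

Varieties are complex, and cohomology has coefficients in $\C$. We refer to \cite{Humphreys} for category $\mathcal{O}$.

\subsection{Richardson varieties and Verma modules}

Let $E$ be the standard flag in $\C^n$. Let $B$ and $B^-$ be the upper and lower triangular Borel subgroups, with unipotent radicals $U$ and $U^-$. The open Richardson variety is $\Rich_{u,v}=C^u\cap C_v$, where $C^u=B^-uE$ and $C_v=BvE$. We write $M_w$ for the Verma module of highest weight $-w\rho-\rho$, and take $\Ext$ in category $\mathcal{O}$. Localization, together with \cite[\S3]{BGS} and \cite[Prop.~4.2.1]{RSW}, gives $\Ext^i(M_u,M_v)\cong H_c^{\ell(u,v)+i}(\Rich_{u,v})$; see also \cite{GL}. By Poincar\'e duality this has the following form.

\begin{theorem}\label{thm:ext}
For $u\le v$ we have $\dim\Ext^{\ell(u,v)-i}(M_u,M_v)=\dim H^i(\Rich_{u,v})$.
\end{theorem}

\subsection{Galleries}

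Write $\pos(F,F')\in S_n$ for the relative position of two complete flags. Given $u,w_1,\dots,w_k\in S_n$, let $\mathcal{G}$ be the variety of sequences of flags $E=F^0,F^1,\dots,F^k$ such that $\pos(F^{j-1},F^j)\le w_j$ for all $j$ and $F^k\in C^u$. Let $\mathcal{G}^\circ\subseteq\mathcal{G}$ be the open subset where $\pos(F^{j-1},F^j)=w_j$ for all $j$.

\begin{proposition}\label{prop:galleries}
If $\mathcal{G}$ is nonempty, it is irreducible of dimension $\sum_j\ell(w_j)-\ell(u)$. If $\mathcal{G}^\circ$ is nonempty and $F^k$ determines each of its points, then $\mathcal{G}^\circ\cong\Rich_{u,v}$ for $v=w_1\cdots w_k$.
\end{proposition}

\begin{proof}
Without the condition $F^k\in C^u$ we obtain an iterated bundle of Schubert varieties, which is irreducible of dimension $\sum\ell(w_j)$. The group $U_u=U\cap uU^-u^{-1}$ has dimension $\ell(u)$, and it identifies $U_u\times C^u$ with an open subset of the flag variety. The preimage of this subset is $U_u\times\mathcal{G}$, which gives the first claim. Under the second hypothesis, the map $F^k$ is injective on the open set $U_u\times\mathcal{G}^\circ$, so its image has dimension $\sum\ell(w_j)$. Hence $\ell(v)=\sum\ell(w_j)$. In that case the sequences with exact relative positions map isomorphically onto $C_v$.
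\end{proof}

\section{Triple systems}\label{sec:triples}

A \emph{triple system} $H$ consists of vertices $1,\dots,r$ and a list of $m$ three-element subsets, with repetitions allowed. Let $\mathsf{S}=\C[t_1,\dots,t_r]$, where $\deg t_a=2$.

\begin{definition}\label{def:Y}
For a triple $\tau=\{a,b,c\}$, let $Y_\tau$ be the free differential graded $\mathsf{S}$-module with basis $1,\varepsilon,\varepsilon',\kappa$, of degrees $0,3,3,4$, and differential
\[
\partial\varepsilon=t_a-t_c,\qquad \partial\varepsilon'=t_b-t_c,\qquad \partial 1=\partial\kappa=0.
\]
Up to isomorphism this is symmetric in $a,b,c$. Let $P_H(z)$ be the Poincar\'e series of the homology of $\bigotimes_\tau Y_\tau$, where the tensor product is over $\mathsf{S}$.
\end{definition}

Apart from $\kappa$ and the grading, $Y_\tau$ is the factor at a trivalent vertex of the reduced \'Swi\k{a}tkowski complex, which computes the homology of configuration spaces of graphs \cite{Swiatkowski,ADK}. Here a variable may occur in any number of factors. The next theorem is the source of Theorem~\ref{thm:pspace}.

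\begin{theorem}\label{thm:universal}
Let $H$ be a triple system, let $L\ge2$, and let $n=9m+(L+2)r$. In time polynomial in $n$ one can construct $u\le v$ in $S_n$ such that
\[
\sum_{i\ge0}\dim\Ext^{\ell(u,v)-i}(M_u,M_v)\,z^i\equiv(1+z)^{11m+(L+1)r}P_H(z)\pmod{z^{L-1}}.
\]
\end{theorem}

The proof uses an explicit model of $\Rich_{u,v}$. Let $\Sigma=\C^2\setminus\{0\}$, and let $e_1,e_2,\dots$ denote standard basis vectors.

\begin{definition}\label{def:model}
Let $Z$ be the variety of data (i) and (ii) below, and let $X$ be the variety of data (i), (ii), and (iii).
\begin{itemize}
\item[(i)] For each triple $\tau=\{a<b<c\}$, injective linear maps $g_1,g_2,g_3:\C^2\to\C^3$, with images $\Pi_1=\langle e_1,e_2\rangle$, $\Pi_2\notin\{\Pi_1,\Pi_3\}$, and $\Pi_3=\langle e_2,e_3\rangle$, such that
\[
g_1e_1\in\Pi_2,\qquad g_2e_1\in\Pi_3,\qquad g_3e_1\in\langle e_3\rangle.
\]
We set $\xi_{\tau,a}=g_1^{-1}e_1$, $\xi_{\tau,b}=g_2^{-1}g_1e_1$, and $\xi_{\tau,c}=g_3^{-1}g_2e_1$. These lie in $\Sigma$.
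\item[(ii)] For each vertex $a$, matrices $h_1,\dots,h_d\in\GL_2$ with $h_j\xi_{\tau_j,a}\in\langle h_{j+1}e_2\rangle$. Here $\tau_1,\dots,\tau_d$ are the triples containing $a$, listed from last to first, and $h_{d+1}=1$. We set $y_a=h_1e_2\in\Sigma$.
\item[(iii)] For each vertex $a$, vectors $x_1,\dots,x_L\in\C^2$ such that consecutive terms of $e_1,x_1,\dots,x_L$ are linearly independent and $x_L\in\langle y_a\rangle$.
\end{itemize}
\end{definition}

Three lemmas are needed. The first describes $Z$. Fix a generator of $H^3(\Sigma)$, and write $[y]$ for its pullback along a map $y$ to $\Sigma$. Let
\[
M=\{\phi\in\C^3\mid(\phi_1,\phi_2)\ne0,\ (\phi_2,\phi_3)\ne0\}.
\]
This space retracts onto the complement of two disjoint circles in $S^5$. By Alexander duality, $H^*(M)$ has a basis consisting of $1$, the classes $s=[(\phi_1,\phi_2)]$ and $s'=[(\phi_3,\phi_2)]$, and one class of degree $4$.

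\begin{lemma}\label{lem:base}
The variety $Z$ is smooth of dimension $20m$, and is an iterated $\mathbb{A}^1$-bundle over $M^m\times(\C^*)^{11m}$. In $H^3(Z)$ we have
\[
[\xi_{\tau,a}]=-s_\tau,\qquad[\xi_{\tau,b}]=s_\tau-s'_\tau,\qquad[\xi_{\tau,c}]=s'_\tau,\qquad[y_a]=-\sum_{\tau\ni a}[\xi_{\tau,a}],
\]
where $s_\tau,s'_\tau$ come from the factor $M$ indexed by $\tau=\{a<b<c\}$.
\end{lemma}

\begin{proof}
Fix $\tau$, and let $\phi$ be the cross product $g_2e_1\times g_2e_2$. It is an equation for $\Pi_2$, and the condition $\Pi_2\notin\{\Pi_1,\Pi_3\}$ says that $\phi\in M$. The lines $\Pi_1\cap\Pi_2$ and $\Pi_2\cap\Pi_3$ are spanned by $p_1=(\phi_2,-\phi_1,0)$ and $p_2=(0,\phi_3,-\phi_2)$. Thus $g_1e_1=c_1p_1$, $g_2e_1=c_2p_2$, and $g_3e_1=c_3e_3$ for units $c_i$. Given $\phi$ and the five units $c_1,c_2,c_3,\det g_1,\det g_3$, each $g_ie_2$ ranges over an affine line. Next choose the matrices in (ii) in the order $h_d,\dots,h_1$. Each of these $3m$ matrices contributes two units (its determinant and the ratio of $h_j\xi_{\tau_j,a}$ to $h_{j+1}e_2$) and an affine line. This proves the first statement.

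Applying the K\"unneth formula to the action $\GL_2\times\Sigma\to\Sigma$ gives
\begin{equation}\label{eq:additive}
[gy]=[ge_1]+[y]
\end{equation}
for all maps $g$ to $\GL_2$ and $y$ to $\Sigma$. In particular $[ge_2]=[ge_1]$, and $[y]$ does not change when $y$ is multiplied by a unit or by a constant matrix. Hence $[h_je_2]+[\xi_{\tau_j,a}]=[h_{j+1}e_2]$, and summing over $j$ gives the formula for $[y_a]$. Regarding $g_1$ and $g_3$ as isomorphisms onto coordinate planes, (\ref{eq:additive}) also gives $[\xi_{\tau,a}]=-[p_1]=-s_\tau$ and $[\xi_{\tau,c}]=[p_2]=s'_\tau$.

Finally, write $\xi_{\tau,b}=(\alpha,\beta)$, so that $c_1p_1=\alpha c_2p_2+\beta g_2e_2$. Since $p_1\times p_2=\phi_2\phi$, the function $\beta$ is a unit times $\phi_2$. On the divisor $D=\{\phi_2=0\}$ we have $\alpha=-c_1\phi_1/(c_2\phi_3)$. The generator of $H^3(\Sigma)$ is the Gysin image of a generator of $H^1(\C^*\times\{0\})$. Therefore $[(f,\phi_2)]=\gamma(f|_D)$, where $\gamma$ is the homomorphism $\mathcal{O}(D)^\times\to H^1(D)\to H^3(Z)$. Units on $Z$ lie in the kernel of $\gamma$, because $H^3(\C^*\times\C)=0$. So $[\xi_{\tau,b}]=\gamma(\phi_1)-\gamma(\phi_3)=s_\tau-s'_\tau$.
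\end{proof}

Condition (iii) is a smooth fiber condition of relative dimension $2L-1$, so $X$ is smooth of dimension $20m+(2L-1)r$. The second lemma identifies $X$. The device of adding auxiliary strands to make a word reduced was used by Williamson \cite{Williamson}.

\begin{lemma}\label{lem:richardson}
We have $X\cong\Rich_{u,v}$ for permutations $u,v\in S_n$ that can be computed in polynomial time.
\end{lemma}

\begin{proof}
We write $\C^n$ as a direct sum of coordinate subspaces $V_i$, indexed by \emph{strands}. The \emph{sinks} are the triples $\tau$, with $V_\tau=\C^3$, and the vertices $a$, with $V_a=\C^2$. The \emph{sources} are of two kinds. For each $a\in\tau$ there is a source $(\tau,a)$ of dimension $2$, with arrows to $\tau$ and to $a$. For each $a$ and $1\le j\le L$ there is a source $(a,j)$ of dimension $1$, with an arrow to $a$. Let $\mathrm{Rep}=\bigoplus_{i\to i'}\Hom(V_i,V_{i'})\subset\mathrm{End}(\C^n)$. Any product of two elements of $\mathrm{Rep}$ is zero.

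Order the strands initially as follows, and number the basis of $\C^n$ accordingly. First list $(\tau,c),(\tau,b),(\tau,a),\tau$ for each triple $\tau=\{a<b<c\}$ in turn. Then list $(a,L),\dots,(a,1),a$ for $a=1,\dots,r$. We perform a sequence of steps of three kinds, each having a type in $S_n$.
\begin{itemize}
\item A \emph{crossing} exchanges two adjacent strands. Its type is the corresponding exchange of two blocks.
\item A \emph{move} takes place inside one strand. Its type is a simple reflection within that block.
\item A \emph{bounce} uses one arrow, at a time when its source immediately precedes its sink, and leaves the order unchanged. For a source of dimension $1$, its type is the simple reflection between the two blocks. For a source of dimension $2$, its type is $3412$ on the source block and the first two positions of the sink block.
\end{itemize}
To \emph{serve} a sink whose sources immediately precede it, we let them bounce on it one at a time, nearest first. After bouncing, a source crosses those that have not yet bounced. This reverses their order. The steps come in three stages.
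\begin{enumerate}
\item Serve each $\tau$, with a move of the plane in $V_\tau$ between consecutive bounces.
\item Using as few crossings as possible, pass to the following order. For $a=1,\dots,r$, list all sources with an arrow to $a$, in their current relative order, and then $a$. After these, list the triples.
\item Serve each $a$, with a move of the line in $V_a$ before each bounce of a source $(a,j)$.
\end{enumerate}
In stage (3), the sources $(a,1),\dots,(a,L)$ bounce first, followed by the $(\tau,a)$ from last to first.

No two strands cross twice. Indeed, the pairs that cross in stage (1) are $(\tau,a),(\tau,b)$ with $a<b$, and they are then already in their final relative order. The pairs that cross in stage (3) share the sink $a$ and have not crossed before. Moreover, a source precedes its sinks at all times.

Given an order of the strands and a complete flag in each $V_i$, concatenation gives a flag in $\C^n$. Let $uE$ be the concatenation, in the final order, of the reverses of the standard flags. Let $w_1,\dots,w_k$ be the types of the steps. The crossings contribute equally to $\sum\ell(w_j)$ and to $\ell(u)$, so
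\begin{equation}\label{eq:dimension}
\sum_j\ell(w_j)-\ell(u)=(26m+2Lr)-(6m+r)=\dim X.
\end{equation}
Since sources precede their sinks in both the initial and the final order, $1+\mathrm{Rep}$ is a closed subgroup of $U^-\cap uU^-u^{-1}$. The latter group acts simply transitively on $C^u$.

Let $\mathcal{G}'\subseteq\mathcal{G}$ be the closed subset of galleries of the following form. We have $F^k=(1+f)uE$ for some $f\in\mathrm{Rep}$. For each $j$, we have $F^j=(1+f_j)\Phi^j$, where $f_j$ is the sum of the components of $f$ on the arrows used in the first $j$ steps, and $\Phi^j$ is a concatenation in the current order. At a crossing, the flags in the $V_i$ are unchanged.

We now compute $\mathcal{G}'\cap\mathcal{G}^\circ$. A crossing automatically has the exact relative position, and a move has it precisely when the relevant subspace changes. At a bounce with component $g$, the relative position is $\pos(\Phi^{j-1},(1+g)\Phi^j)$. For a source of dimension $1$, exactness says that no flag in any $V_i$ changes and that the image of $g$ is the current line of the sink. For a source of dimension $2$, recall that two flags in a $4$-dimensional space have position $3412$ if and only if
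\[
F_2\cap F'_2=0,\qquad F'_1\subset F_3,\qquad F_1\subset F'_3.
\]
So exactness says that $g$ is an isomorphism onto the current plane of the sink, and that the only change in the flags is that the lines $l$ of the source and $l'$ of the sink become $g^{-1}l'$ and $gl$.

Follow these rules from the standard flags to their reverses. Stage (1) produces exactly the data (i), and leaves the line $\langle\xi_{\tau,a}\rangle$ in $V_{(\tau,a)}$. In stage (3), the sources $(a,j)$ produce the vectors $x_j$, and the sources $(\tau_j,a)$ produce the matrices $h_j$. The line of $(\tau_j,a)$ must end as $\langle e_2\rangle$, so the line of $V_a$ is $\langle h_je_2\rangle$ just before this bounce. Just after it, that line is $\langle h_j\xi_{\tau_j,a}\rangle$, and at the end it is $\langle e_2\rangle$. These are the conditions in (ii) and (iii). Thus $\mathcal{G}'\cap\mathcal{G}^\circ\cong X$, and each of its points is determined by $f$, hence by $F^k$.

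By (\ref{eq:dimension}) and Proposition~\ref{prop:galleries}, the closed subset $\mathcal{G}'$ has the same dimension as the irreducible variety $\mathcal{G}$. So $\mathcal{G}'=\mathcal{G}$ and $\mathcal{G}^\circ\cong X$. The second part of Proposition~\ref{prop:galleries} completes the proof, with $v=w_1\cdots w_k$.
\end{proof}

The third lemma says that a long chain of lines behaves like a path in $\PP^1$. This is a geometric form of the stabilization of long twists in link homology (compare \cite{Hogancamp}). Let
\[
A_L=\{(l_1,\dots,l_L)\in(\PP^1)^L\mid\langle e_1\rangle\ne l_1\ne l_2\ne\dots\ne l_L\}.
\]
This variety is contractible, and the map $\pi:A_L\to\PP^1$ given by $l_L$ is smooth. We write $\Omega$ for complex-valued differential forms, and fix a closed $3$-form $\sigma$ representing the generator of $H^3(\Sigma)$.

\begin{lemma}\label{lem:chains}
Let $T$ be a smooth connected variety with morphisms $y_1,\dots,y_r:T\to\Sigma$, and let $T'=T\times_{(\PP^1)^r}A_L^r$. In degrees at most $L-2$, the cohomology of $T'$ agrees with that of
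\[
\Omega(T)\otimes\Lambda(\theta_1,\dots,\theta_r)\otimes\C[\omega_1,\dots,\omega_r],
\]
where $\deg\theta_a=1$, $\deg\omega_a=2$, $d\theta_a=0$, and $d\omega_a=y_a^*\sigma$.
\end{lemma}

\begin{proof}
Let $K_L=R\pi_!\C$. Then $K_1$ is the extension by zero of the constant sheaf on $\mathbb{A}^1$. Since $A_{L+1}$ is the complement of the graph of $\pi$ in $A_L\times\PP^1$, there is a distinguished triangle $K_{L+1}\to\C[-2L]\to K_L\to$. By induction, the nonzero cohomology sheaves of $K_L$ are $K_1$ in degree $L-1$ and the constant sheaf $\C$ in each degree from $L$ to $2L-2$.

Let $\mathcal{K}$ be the pullback to $\Sigma$ of $R\mathcal{H}om(\tau_{\ge L}K_L,\C)[2-2L]$. Its cohomology sheaves are $\C$ in degrees $0,\dots,L-2$ and zero otherwise. By base change, $H_c^*(T')$ is the compactly supported cohomology on $T$ of the tensor product of the pullbacks of $K_L$. Replacing $K_L$ by $\tau_{\ge L}K_L$ does not affect degrees greater than $2\dim T'-(L-1)$. Duality on $T$ and on $T'$ now gives
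\begin{equation}\label{eq:stable}
H^i(T')\cong H^i\Big(T,\bigotimes_a y_a^*\mathcal{K}\Big)\qquad(i\le L-2).
\end{equation}

The inclusion $\Lambda(\sigma)\to\Omega(\Sigma)$ is a quasi-isomorphism. Hence $N\mapsto\Omega_\Sigma\otimes_{\Lambda(\sigma)}N$ is an equivalence from perfect dg $\Lambda(\sigma)$-modules to the triangulated category generated by the constant sheaf, which contains $\mathcal{K}$. Taking a minimal model, we obtain
\[
\mathcal{K}\cong(\Omega_\Sigma\otimes V,\ d+\sigma\delta),
\]
where $V$ has dimension one in each degree $0,\dots,L-2$ and $\delta$ is an endomorphism of degree $-2$.

Apply (\ref{eq:stable}) with $T=\Sigma$, $r=1$, and $y_1=\mathrm{id}$. Then $T'$ is a $\C^*$-bundle over $A_L$, so it has no cohomology in degrees above $1$. Thus $\delta$ is injective in degrees $2,\dots,L-2$. It follows that $(V,\delta)$ is the part of $(\Lambda(\theta)\otimes\C[\omega],\partial/\partial\omega)$ in degrees at most $L-2$. Substituting this into (\ref{eq:stable}) proves the lemma.
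\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
By Theorem~\ref{thm:ext} and Lemma~\ref{lem:richardson}, it suffices to compute $H^*(X)$. Replacing each $x_j$ by its span makes $X$ a principal $(\C^*)^{Lr}$-bundle over $Z\times_{(\PP^1)^r}A_L^r$. This bundle is pulled back from the contractible space $A_L^r$, so it contributes a factor $(1+z)^{Lr}$. We apply Lemma~\ref{lem:chains} to the base.

The space $M$ is homotopy equivalent to a $5$-manifold and has reduced cohomology only in degrees $3$ and $4$. So we can represent a basis of this cohomology by closed forms whose products all vanish. By Lemma~\ref{lem:base}, there is then a quasi-isomorphism of differential graded algebras
\[
H^*(Z)=H^*(M)^{\otimes m}\otimes H^*\big((\C^*)^{11m}\big)\longrightarrow\Omega(Z).
\]
After adding a $2$-form to each $\omega_a$, we may therefore replace $\Omega(Z)$ by $H^*(Z)$, with $d\omega_a=[y_a]$. The torus and the $\theta_a$ contribute a factor $(1+z)^{11m+r}$. By Lemma~\ref{lem:base}, what remains is $H^*(M)^{\otimes m}\otimes\C[\omega_1,\dots,\omega_r]$ with differential
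\[
\sum_a[y_a]\frac{\partial}{\partial\omega_a}
=-\sum_{\tau=\{a<b<c\}}\left([\xi_{\tau,a}]\Big(\frac{\partial}{\partial\omega_a}-\frac{\partial}{\partial\omega_c}\Big)+[\xi_{\tau,b}]\Big(\frac{\partial}{\partial\omega_b}-\frac{\partial}{\partial\omega_c}\Big)\right).
\]
The classes $[\xi_{\tau,a}]$ and $[\xi_{\tau,b}]$ form a basis of $H^3(M)$. The graded dual of $\C[\omega_1,\dots,\omega_r]$ is $\mathsf{S}$, with $t_a$ adjoint to $\partial/\partial\omega_a$. So the graded dual of this complex is $\bigotimes_\tau Y_\tau$.
\end{proof}

\section{Applications of Theorem~\ref{thm:universal}}\label{sec:applications}

We now use the complexes $Y_\tau$ to simulate Koszul complexes, and Koszul complexes to simulate Turing machines.

\subsection{Gadgets}

A \emph{gadget} in a finite set of variables $t_a$ is a $\Q(z)$-linear combination of free dg modules over the polynomial ring in these variables. The modules are required to be nonnegatively graded and of finite dimension in each degree. Gadgets are multiplied by the tensor product. For a variable $t_c$, we write $\int G\,dt_c$ for the restriction of scalars which forgets the action of $t_c$.

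A \emph{network} is a product of gadgets, each placed on a tuple of distinct variables. Its \emph{value} is the Poincar\'e series of its homology, extended multilinearly. We identify two gadgets if exchanging them never changes the value of a network. Thus quasi-isomorphic modules are equal, direct sums are sums, and a shift in degree is multiplication by a power of $z$.

For a homogeneous polynomial $f$ of polynomial degree $k$, let $\{f\}$ be its Koszul complex. It has basis $1,\varepsilon$, with $\deg\varepsilon=2k+1$ and $\partial\varepsilon=f$. If $g$ divides $f$, then $\{g\}\{f\}=(1+z^{2k+1})\{g\}$. Hence the gadgets
\[
e_f=\{f\}/(1+z^{2k+1})
\]
are idempotents, and $e_ge_f=e_g$ when $g$ divides $f$.

For a fixed finite set $\mathcal{F}$ of gadgets, let $\Eval(\mathcal{F})$ be the following problem: given a network of gadgets from $\mathcal{F}$ and an integer $D$ in unary, compute its value up to order $z^D$. We say that $G$ \emph{can be added} to $\mathcal{F}$ if $\Eval(\mathcal{F}\cup\{G\})$ has a polynomial-time Turing reduction to $\Eval(\mathcal{F})$. Clearly this holds if $G$ is built from members of $\mathcal{F}$ by products, restriction of scalars, and scaling. We also use the interpolation method of Valiant \cite{Valiant}.

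\begin{lemma}\label{lem:interpolation}
Let $E_0,\dots,E_s$ be orthogonal idempotent gadgets, and suppose that $G=\sum\lambda_iE_i$ belongs to $\mathcal{F}$. If the $\lambda_i$ are nonzero and $\lambda_1/\lambda_0,\dots,\lambda_s/\lambda_0$ are multiplicatively independent, then any gadget $\sum\mu_iE_i$ with $\mu_i\in\Q(z)$ can be added to $\mathcal{F}$.
\end{lemma}

\begin{proof}
A network with $p$ copies of the new gadget has value $\sum_\alpha c_\alpha\mu^\alpha$. Here $\alpha$ runs over the polynomially many exponent vectors of sum $p$, and the series $c_\alpha$ do not depend on $\mu$. Replacing each copy by $G^j$ gives the value $\sum_\alpha c_\alpha(\lambda^\alpha)^j$. The $\lambda^\alpha$ are distinct and nonzero, so polynomially many values of $j$ give an invertible Vandermonde system for the $c_\alpha$. Its inverse over $\Q(z)$ is computable in polynomial time, and its entries have poles of polynomially bounded order at $z=0$. Thus polynomial precision suffices.
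\end{proof}

\begin{lemma}\label{lem:quadrics}
The gadgets $\{t_a-t_0\}$ and $\{(t_a-t_0)(t_b-t_0)\}$ can be added to the set consisting of the single gadget $Y$ of Definition~\ref{def:Y}.
\end{lemma}

\begin{proof}
Put $x=t_a-t_0$, $y=t_b-t_0$, and $s=t_c-t_0$. Write $Y_{\{a,c,0\}}=N_x+z^4$, where $N_x$ has basis $1,\varepsilon_x,\varepsilon'_x$ with $\partial\varepsilon_x=x$ and $\partial\varepsilon'_x=s$. Define $N_y$ similarly. These complexes have an additional grading, in which $s$, $\varepsilon'_x$, and $\varepsilon'_y$ have weight $1$ and the other generators have weight $0$.

The weight $0$ part of $N_x$ is $\{x\}$. In weight $k\ge1$, it is quasi-isomorphic to a free module on one generator, of degree $2k+3$. Therefore
\[
\int Y_{\{a,c,0\}}\,dt_c=\{x\}+\frac{z^5+z^4}{1-z^2}=\lambda(1-e_x)+(\lambda+1+z^3)e_x,\qquad\lambda=\frac{z^4}{1-z}.
\]
The ratio of the two coefficients has a pole at $z=0$. By Lemma~\ref{lem:interpolation}, any fixed combination of $1$ and $e_x$ can be added. In particular, $\{x\}$ can be added.

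Next consider $N_xN_y$. Its weight $0$ part is $\{x\}\{y\}$. In weight $k\ge2$, it is a shift of the complex obtained by setting $s=1$, which is quasi-isomorphic to the free module on the cycle $(\varepsilon_x-x\varepsilon'_x)(\varepsilon_y-y\varepsilon'_y)$. This generator lies in degree $2k+6$. In weight $1$ we obtain the subcomplex of the same complex which omits $\varepsilon'_x\varepsilon'_y$. The quotient is free on a generator of degree $4$, and the cycle maps to $xy$ times this generator. So the weight $1$ part is $z^3\{xy\}$. Summing over all weights gives
\[
Q:=\int Y_{\{a,c,0\}}Y_{\{b,c,0\}}\,dt_c=\{x\}\{y\}+z^3\{xy\}+z^4\big(\{x\}+\{y\}\big)+\lambda_0,
\]
where $\lambda_0=z^8(1+z)/(1-z)$. On the orthogonal idempotents
\[
1-e_{xy},\qquad e_{xy}(1-e_x)(1-e_y),\qquad e_x(1-e_y),\qquad e_y(1-e_x),\qquad e_xe_y,
\]
the coefficients of $Q$ are $\lambda_0,\lambda_1,\lambda_2,\lambda_2,\lambda_3$, where
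\begin{align*}
\lambda_1&=\lambda_0+z^3(1+z^5),\\
\lambda_2&=\lambda_1+z^4(1+z^3),\\
\lambda_3&=\lambda_1+2z^4(1+z^3)+(1+z^3)^2.
\end{align*}
Multiply $Q$ by $1-e_x+(\lambda_1/\lambda_2)e_x$ and by the same gadget in $y$. The result is
\[
\lambda_1\big(\rho_1(1-e_{xy})+(e_{xy}-e_xe_y)+\rho_2e_xe_y\big),\qquad\rho_1=\frac{\lambda_0}{\lambda_1},\quad\rho_2=\frac{\lambda_1\lambda_3}{\lambda_2^2}.
\]
At $z=0$, the functions $\rho_1$ and $\rho_2$ have orders $5$ and $-3$. At $z=-1$, the functions $\lambda_i/(1+z)$ take the values $\frac12,-\frac92,-\frac32,\frac32$, so $\rho_1(-1)=-\frac19$ and $\rho_2(-1)=-3$. A relation $\rho_1^i\rho_2^j=1$ thus forces $5i=3j$ and $j=2i$, whence $i=j=0$. By Lemma~\ref{lem:interpolation}, the gadget $\{xy\}$ can be added.
\end{proof}

\subsection{Ideal membership}

Call a polynomial \emph{elementary} if it has the form $t_a-t_c$ or $(t_a-t_c)(t_b-t_c)$, with $a,b,c$ distinct. The following lemma is a variant of the known $\PSPACE$-hardness of membership in homogeneous ideals \cite{Mayr}.

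\begin{lemma}\label{lem:membership}
Given elementary polynomials $f_1,\dots,f_p$ and a product $g=\prod_{i=1}^k(t_0-t_{a_i})$, with $0,a_1,\dots,a_k$ distinct, it is $\PSPACE$-hard to decide whether $g\in(f_1,\dots,f_p)$.
\end{lemma}

\begin{proof}
Consider a deterministic Turing machine running on $k$ tape cells. A configuration is a word of length $k$ containing exactly one \emph{head symbol}, which records the state. Each step rewrites two adjacent cells, one of which holds the head symbol before the step and one after. Accepting configurations admit no step.

For each cell $i$ and symbol $\alpha$, introduce a variable $t_{i,\alpha}$ and put $x_{i,\alpha}=t_{i,\alpha}-t_0$. Configurations become monomials of degree $k$ in the $x_{i,\alpha}$, and each rewriting rule $\varrho$ at a given position takes the form $x_1x_2\to x_3x_4$. For each such rule introduce a variable $t_\varrho$ and put $w_\varrho=t_\varrho-t_0$. Let $J$ be generated by the $x_{i,\alpha}$ for accepting head symbols $\alpha$, together with the polynomials
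\[
w_\varrho x_j\quad(1\le j\le4),\qquad(x_1-w_\varrho)(x_2-w_\varrho),\qquad(x_3-w_\varrho)(x_4-w_\varrho)
\]
for every rule. All of these are elementary. Without changing $J$, the last two may be replaced by $x_1x_2+w_\varrho^2$ and $x_3x_4+w_\varrho^2$. Up to sign, the initial configuration is a product $g$ of the required form. If the machine accepts, then $g\in J$.

For the converse, let $\mathcal{C}$ be the set of configurations from which the machine does not accept. By determinism, $\mathcal{C}$ is closed under steps in both directions. Define a linear functional on polynomials of degree $k$ in the $x$'s and $w$'s as follows. It takes the value $1$ on $\mathcal{C}$. It takes the value $-1$ on $\nu w_\varrho^2$ whenever $\nu x_1x_2\in\mathcal{C}$, or equivalently $\nu x_3x_4\in\mathcal{C}$, where $\varrho$ is the rule $x_1x_2\to x_3x_4$. It vanishes on all other monomials.

A monomial $\nu w_\varrho^2$ as above contains no head symbol and no variable from the two cells of $\varrho$. It follows that the functional vanishes on every monomial multiple of degree $k$ of a generator of $J$. If the machine does not accept, the functional is nonzero on $g$, so $g\notin J$.
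\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pspace}]
We first prove hardness. By Theorem~\ref{thm:universal} with $L=D+2$, the problem $\Eval(\{Y\})$ reduces to computing dimensions of $\Ext$ groups. By Lemma~\ref{lem:quadrics}, we can therefore evaluate any product of Koszul complexes of elementary polynomials.

Let $f_1,\dots,f_p$ and $g$ be as in Lemma~\ref{lem:membership}, and put $K=\{f_1\}\cdots\{f_p\}$. The homology of $K$ is $\C$ in degree $0$ and vanishes in negative degrees. So there is an exact sequence
\[
\C\xrightarrow{\ g\ }H_{2k}(K)\longrightarrow H_{2k}(K\{g\})\longrightarrow0,
\]
where subscripts are total degrees. The class of $g$ in $H_{2k}(K)$ is zero if and only if $g\in(f_1,\dots,f_p)$. Thus it suffices to evaluate $K$ and $K\{g\}$.

It remains to simulate the one factor $\{g\}$. Let $g_j(t)=\prod_{i\le j}(t-t_{a_i})$, so that $g=g_k(t_0)$. For variables $s$ and $t$ distinct from each other and from the $t_{a_i}$, we claim that
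\begin{equation}\label{eq:recursion}
\int\{g_j(s)\}\,\{(t-s)(t-t_{a_{j+1}})\}\,ds=\{g_{j+1}(t)\}+(z^2+z^4+\dots+z^{2j-2})\{t-t_{a_{j+1}}\}.
\end{equation}
Indeed, $\{g_j(s)\}$ is quasi-isomorphic to the quotient ring by $g_j(s)$. Over the remaining variables, this ring is free with basis $(s-t)^i$ for $0\le i<j$. Multiplication by $s-t$ is a companion matrix, which homogeneous column operations reduce to the diagonal matrix with entries $\pm g_j(t),1,\dots,1$. Multiplying by $t-t_{a_{j+1}}$ gives (\ref{eq:recursion}).

Iterating (\ref{eq:recursion}) with fresh variables expresses $K\{g\}$ as a linear combination of at most $k$ networks of elementary Koszul complexes. These networks and their coefficients are computable in polynomial time. By Lemma~\ref{lem:membership}, the problem is $\PSPACE$-hard.

For the upper bound, let $\mathfrak{n}$ be the span of the positive root spaces. We have $\Ext^i(M(\lambda),M(\mu))\cong H^i(\mathfrak{n},M(\mu))_\lambda$ \cite[\S6.15]{Humphreys}. The weight $\lambda$ part of the Chevalley--Eilenberg complex has a basis indexed by pairs consisting of a set of positive roots and a PBW monomial. The degree of the monomial is at most the height of $\mu-\lambda$, which is $O(n^3)$. So basis elements have labels of polynomial length. Each matrix entry of the differential is an integer of polynomial length, and is computed in polynomial space by a PBW straightening recursion of polynomial depth. The rank of a matrix can be computed in space polylogarithmic in its size \cite{Mulmuley}. Hence the dimensions of the cohomology groups can be computed in polynomial space.
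\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:no-formula}]
A $\GapP$ function can be evaluated with two calls to a $\#\mathsf{P}$ oracle. If the dimensions could be computed in polynomial time from such values, then Theorem~\ref{thm:pspace} would give $\PSPACE\subseteq\PsP$. The reverse inclusion always holds.
\end{proof}

\section{Failure of combinatorial invariance}\label{sec:invariance}

Let $\Gamma$ be a connected graph on $\{1,\dots,r\}$ with $r\ge2$, and choose integers $a_{ij}=a_{ji}\ge2$ on its edges. Put $a_{ij}=0$ for non-adjacent $i\ne j$. The generalized Cartan matrix with off-diagonal entries $-a_{ij}$ has as its Weyl group the right-angled Coxeter group in which $s_i$ and $s_j$ commute exactly when they are not adjacent in $\Gamma$. This Coxeter system does not depend on the choice of the $a_{ij}$. The word $v=(s_1\cdots s_r)^2$ is reduced.

By \cite[Thm.~3.3]{GLS}, the unipotent cell $\Rich_{e,v}$ is a cluster variety. The seed of this word has $r$ mutable and $r$ frozen variables. Up to an overall sign, the mutable part of its exchange matrix is the skew-symmetric matrix with $b_{ij}=a_{ij}$ for $i<j$, and the frozen part is unitriangular. So the seed is acyclic and of really full rank, and the Gysin complex of Lam--Speyer computes the cohomology. We state their result for this case in algebra form.

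\begin{theorem}[Lam--Speyer \cite{LS}]\label{thm:LS}
Let $\mathcal{A}$ be the graded-commutative algebra generated by elements $\theta_i,\eta_i$ of degree $1$ and $\epsilon_i$ of degree $2$, for $1\le i\le r$, subject to
\[
\epsilon_i^2=0,\qquad\epsilon_i\epsilon_j=0\ \ (ij\in\Gamma),\qquad\epsilon_i\theta_i=0,\qquad\epsilon_i\Big(\eta_i+\sum_jb_{ji}\theta_j\Big)=0.
\]
Let $d\theta_i=\epsilon_i$ and $d\eta_i=d\epsilon_i=0$. Then $H^*(\Rich_{e,v})\cong H^*(\mathcal{A},d)$ as graded vector spaces.
\end{theorem}

Here $\theta_i$ is the logarithmic differential of the $i$th mutable variable, and $\eta_i$ is that of the frozen part of the $i$th exchange ratio. For an independent set $I$ of $\Gamma$, the coefficients of $\prod_{i\in I}\epsilon_i$ form the cohomology of the stratum where exactly the mutable variables in $I$ vanish, and $d$ is the sum of the residue maps.

The algebra $\mathcal{A}$ has a basis of monomials in which each vertex $i$ contributes one of $1,\theta_i,\epsilon_i,\eta_i,\theta_i\eta_i$, and the vertices contributing $\epsilon_i$ are independent. The differential preserves the \emph{weight} of a monomial, which is its number of factors. It decomposes as $d=d_0+d_1$, where $d_0$ replaces a contribution $\theta_i$ by $\epsilon_i$, and $d_1$ replaces a contribution $\theta_i\eta_i$ by $-\sum_jb_{ji}\epsilon_i\theta_j$. Thus $d_0$ preserves the number of $\eta$'s and $d_1$ lowers it.

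The complex $(\mathcal{A},d_0)$ is a direct sum. To specify a summand, fix the set $I'$ of vertices which contribute $\theta_i$ or $\epsilon_i$, and fix the contributions of all other vertices. The summand is the augmented cochain complex of the independence complex $\Delta(I')$ of the subgraph induced on $I'$. Its part with $k$ factors $\epsilon_i$ computes $\widetilde H^{k-1}(\Delta(I'))$.

\begin{proof}[Proof of Theorem~\ref{thm:not-invariant}]
Let $r=10$ and $A_k=\{2k-1,2k\}$ for $1\le k\le5$. Join two vertices of $\Gamma$ when they lie in cyclically consecutive parts. We study the cohomology $\mathcal{H}$ of $\mathcal{A}$ in degree $7$ and weight $5$, where every monomial has two factors $\epsilon_i$.

The two vertices of a part have the same neighbors. So if $I'$ contains both, deleting one does not change the homotopy type of $\Delta(I')$. The independence complex of a $5$-cycle is a pentagon. Hence $\widetilde H^1(\Delta(I'))$ is one-dimensional if $I'$ meets all five parts, and is zero otherwise. In weight $5$, this forces $I'$ to be a transversal and leaves no room for an $\eta$. Inducting on the number of $\eta$'s, we see that $\mathcal{H}$ is spanned by the classes
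\[
y(i_1,\dots,i_5)=\epsilon_{i_1}\theta_{i_2}\theta_{i_3}\epsilon_{i_4}\theta_{i_5},\qquad i_k\in A_k.
\]
Up to a sign independent of the indices, this class is also represented by $\theta_{i_1}\theta_{i_2}\epsilon_{i_3}\theta_{i_4}\epsilon_{i_5}$, since both monomials are dual to edges of the pentagon.

We first show that $\mathcal{H}=0$ for generic $a_{ij}$. We have
\[
d(\theta_{i_1}\eta_{i_1}\theta_{i_3}\epsilon_{i_4}\theta_{i_5})=-\sum_{j\in A_2\cup A_5}b_{ji_1}\epsilon_{i_1}\theta_j\theta_{i_3}\epsilon_{i_4}\theta_{i_5}.
\]
The terms with $j\in A_5$ do not meet $A_2$, so they are exact. This relation, and its image under the reflection of the $5$-cycle fixing $A_2$, give
\[
\sum_{j\in A_2}a_{i_1j}\,y(i_1,j,i_3,i_4,i_5)=0=\sum_{j\in A_2}a_{i_3j}\,y(i_1,j,i_3,i_4,i_5).
\]
Hence $\mathcal{H}=0$ whenever $(a_{i_1j})_{j\in A_2}$ and $(a_{i_3j})_{j\in A_2}$ are linearly independent for all $i_1\in A_1$ and $i_3\in A_3$.

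Now suppose that $a_{ij}=2$ on every edge. Then $(\mathbb{Z}/2)^5$ acts on $(\mathcal{A},d)$ by exchanging the two vertices in each part. Consider the direct summand of weight $5$ on which all five exchanges act by $-1$. Its monomials involve every part, so they have exactly one factor from each part. Thus $d_1$ vanishes on this summand. Its $\eta$-free part is a further direct summand, isomorphic to the augmented cochain complex of a pentagon. Therefore $\mathcal{H}\ne0$.

The matrix of $d$ in the monomial basis depends polynomially on the $a_{ij}$. So the dimension of the cohomology in each degree and weight is upper semicontinuous, and all of these dimensions attain their minima on a nonempty Zariski open set. This set contains a point whose coordinates are integers $a_{ij}\ge2$. Compare this point with the point where all $a_{ij}$ equal $2$. The cohomology in degree $7$ is no larger in any weight, and is strictly smaller in weight $5$. By Theorem~\ref{thm:LS}, the two varieties $\Rich_{e,v}$ have different seventh Betti numbers.
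\end{proof}

\end{document}
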